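\documentclass{amsart}
\usepackage{amsthm, amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\A}{\mathbb A}
\newcommand{\f}{\mathbf f}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title[Donaldson-Thomas invariants without a potential]{\bf The $\ell$-adic integral identity for Witt vectors and Donaldson-Thomas invariants without a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In Kontsevich-Soibelman's theory, an object of a non-commutative Calabi-Yau threefold is weighted by the Milnor fiber of a potential. In characteristic $p$ a potential need not exist, and the moduli spaces need not be critical loci of functions. We show that a Witt vector of polynomials can take its place. To such a vector we attach an $\ell$-adic complex of vanishing cycles which satisfies the Milnor formula, the Thom-Sebastiani theorem and the integral identity. This yields an integration map, hence the wall-crossing formula, for every quiver with a cyclically symmetric superpotential over every finite field.
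\end{abstract}
\maketitle

\section{Introduction}\label{sec1}
Kontsevich and Soibelman \cite{KS} obtain Donaldson-Thomas invariants by mapping the Hall algebra of a $3$-dimensional Calabi-Yau category to a quantum torus. Harder-Narasimhan filtrations give a factorization in the Hall algebra, and this becomes the wall-crossing formula once the map is known to be multiplicative. The map weights an object by the Milnor fiber of its potential, and its multiplicativity rests on the integral identity.

The $\ell$-adic identity for polynomials is the subject of L\^e's article \cite{Le1}. Motivic versions were then proved in \cite{Le2, NP, LN}, and Richarz \cite{Ri} showed in general that nearby cycles commute with hyperbolic localization. In characteristic zero there are now global versions on $(-1)$-shifted symplectic stacks \cite{Bu, KPS}. For quivers, the integration map is due to Reineke \cite{Re} when there are no relations, and potentials are treated by point counts or exponential sums in \cite{KS2, Mo, Fei}.

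The weights in these works come from a \emph{function}. What a cyclic structure provides directly is only a closed $1$-form, and to integrate it one divides the term of degree $m$ by $m$. In characteristic $p$ this is a real obstruction. It is the reason why Fu's Darboux theorem \cite{Fu} uses a stronger notion of closed form than the de Rham one. The purpose of this article is to construct the integration map when the function does not exist.

Let $k=\mathbb F_q$ be of characteristic $p$, let $\ell\ne p$ be a prime, and let $Q$ be a finite quiver. A \emph{superpotential} is a formal $k$-linear combination $\Phi$ of closed paths of length at least $2$ which is invariant under the rotation $a_1a_2\cdots a_m\mapsto a_2\cdots a_ma_1$ (cf. \cite{Bo, VdB}). Write $\Phi=\sum_a r_a\,a$, the sum being over the arrows. If $\Phi$ is a finite sum, let $\mathcal A$ be the category of finite-dimensional representations of $Q$ over $k$ satisfying the relations $r_a=0$. If $\Phi$ is infinite, let $\mathcal A$ consist of the nilpotent ones.

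The $r_a$ are the cyclic derivatives of a potential exactly when no path occurring in $\Phi$ is a $p$-th power. This fails, for instance, for the Sklyanin relations
$$ayz+bzy+cx^2,\qquad azx+bxz+cy^2,\qquad axy+byx+cz^2\qquad(c\neq 0)$$
in characteristic $3$. It also fails for one loop and $\Phi=x^p$. In the latter case, for $p$ odd, no change of presentation helps: the moduli scheme of one-dimensional modules is not the critical scheme of any function (Example \ref{heil}).

Let $H(\mathcal A)$ be the Hall algebra over $\Ql$. In the product $[E]\cdot[F]$, the coefficient of $[M]$ counts the subobjects of $M$ isomorphic to $E$ with quotient isomorphic to $F$. Let $\chi$ be the Euler form of $Q$ and put $\langle\gamma,\gamma'\rangle=\chi(\gamma,\gamma')-\chi(\gamma',\gamma)$. Fix a square root of $q$. The quantum torus $\mathcal R$ has a basis $\hat e_\gamma$ indexed by dimension vectors, with
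$$\hat e_\gamma\hat e_{\gamma'}=q^{\frac12\langle\gamma,\gamma'\rangle}\hat e_{\gamma+\gamma'}.$$

\begin{theorem}\label{main}
For every superpotential $\Phi$ there is a $\Ql$-valued function $w$ on the isomorphism classes of $\mathcal A$ with the following properties.
\begin{itemize}
\item[(i)] The linear map
$$I:H(\mathcal A)\to\mathcal R,\qquad [M]\mapsto \frac{q^{\frac12\chi(\gamma,\gamma)}\,w(M)}{|\Aut M|}\,\hat e_\gamma\quad(\gamma=\dim M),$$
is a homomorphism of unital algebras.
\item[(ii)] If $\Ext^1_{\mathcal A}(M,M)=0$, then $w(M)\neq0$.
\item[(iii)] If $\Phi$ is finite, then $w(M)$ is a Frobenius trace on the stalk at $M$ of a shifted perverse sheaf on the representation scheme. If moreover the miniversal deformation ring of $M$ has finite length $\mu$, this stalk is concentrated in one degree and has dimension $\mu$.
\end{itemize}
\end{theorem}

Fix a central charge on $\mathcal A$. For a strict sector $V$, let $A_V$ be the sum of $I([M])$ over the objects whose Harder-Narasimhan factors have central charge in $V$. It lies in the completion of $\mathcal R$. The existence and uniqueness of Harder-Narasimhan filtrations, together with (i), give the Factorization Property.

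\begin{corollary}
If $V=V_1\sqcup V_2$ in clockwise order, then $A_V=A_{V_1}A_{V_2}$. In particular, the product over the whole upper half plane does not depend on the central charge.
\end{corollary}

The sheaves in Theorem \ref{main} come from a general construction. Let $U$ be a smooth $k$-scheme and $\f=(f_0,\dots,f_N)$ a Witt vector of regular functions on $U$. It has a differential
$$\delta\f:=\sum_{i=0}^N f_i^{\,p^{N-i}-1}df_i,$$
which is closed but in general not exact. Let $\Psi_\f$ be the complex of nearby cycles at $t=0$ of the Artin-Schreier-Witt sheaf attached to $[t^{-1}]\f$ on $U\times\mathbb G_m$.

\begin{theorem}\label{witt}
Let $U$ be smooth of pure dimension $n$.
\begin{itemize}
\item[(i)] The complex $\Psi_\f[n]$ is perverse and is supported on the zero scheme of $\delta\f$.
\item[(ii)] {\rm(Thom-Sebastiani)} For Witt vectors of the same length on $U$ and $U'$, one has $\Psi_{\f\boxplus\f'}\cong\Psi_\f\boxtimes\Psi_{\f'}$, where $\f\boxplus\f'$ is the Witt sum of the pullbacks to $U\times U'$.
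\item[(iii)] {\rm(Milnor formula)} If $U=\A^n$ and $x$ is an isolated point of length $\mu$ of the zero scheme of $\delta\f$ over $\bar k$, then $(\Psi_\f)_x$ is concentrated in degree $n$ and has dimension $\mu$.
\item[(iv)] {\rm(Integral identity)} Let $\mathbb G_m$ act linearly on $U=\A^{d_1}\times\A^{d_2}\times\A^{d_3}$, with positive, negative and zero weights on the three factors. Assume that the components of $\f$ are invariant, and put $\mathbf g=\f(0,0,\cdot)$. Then for $z\in\A^{d_3}(k)$,
$$R\Gamma_c\big(\A^{d_1}_{\bar k}\times\{(0,z)\},\Psi_\f\big)\cong R\Gamma_c(\A^{d_1}_{\bar k},\Ql)\otimes(\Psi_{\mathbf g})_z.$$
\end{itemize}
The isomorphisms in (ii) and (iv) respect the action of the Galois group of $k((t))$.
\end{theorem}

For $N=0$ the construction goes back to Laumon's local Fourier transform \cite{La}, and its use for Thom-Sebastiani to Deligne (see \cite{LFu, Il2}). Parts (ii) and (iv) are direct applications of theorems of Gabber and Richarz. Parts (i) and (iii) rest on Saito's theory of wild ramification: after a purely inseparable change of the parameter $t$, the form $\delta\f$ becomes the characteristic form of the sheaf. The link with superpotentials is that the Witt vector given by the characteristic polynomial of a matrix $v$, as in \cite{Al, He}, is a substitute for $p^{-s}\tr(v^{p^s})$.

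These results fall short of a full theory in characteristic $p$. They concern the abelian category $\mathcal A$, not its derived category, and they do not cover compact Calabi-Yau threefolds. The obstacle is explained in Remark \ref{limit}. For an infinite $\Phi$ the function $w$ is obtained by a non-constructive limit.

\section{Preliminaries on Witt vectors and nearby cycles}\label{sec2}

\subsection{Notation}
Put $R=k[[t]]$ and $K=k((t))$. Let $G_K$ be the absolute Galois group of $K$, and fix $\sigma\in G_K$ lifting the geometric Frobenius. We write $W_{N+1}$ for the $p$-typical Witt vectors of length $N+1$, $V$ for the Verschiebung, and $[c]$ for the Teichm\"uller representative of $c$.

Fix an injective character $\psi:\mathbb Z/p^{N+1}\to\Ql^\times$. For a $k$-scheme $X$ and $\f\in W_{N+1}(\mathcal O(X))$, the Lang torsor and $\psi$ define a lisse sheaf $\mathcal L(\f)$ of rank one. It satisfies $\mathcal L(\f+\f')\cong\mathcal L(\f)\otimes\mathcal L(\f')$, and its Frobenius trace at $x\in X(k)$ is $\psi(\Tr_{k/\mathbb F_p}\f(x))$.

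The sheaf $\mathcal L(\f)$ is defined over a finite extension of $\mathbb Z_\ell$. The theorems quoted below for finite coefficients are applied to its reductions, and one passes to the limit as usual. In particular, vanishing of stalks and Euler characteristics can be checked modulo the maximal ideal.

\subsection{The differential of a Witt vector}
The map $\delta$ is Serre's map $F^Nd$. On the ring $\mathbb Z[f_0,\dots,f_N]$ it is given by
\begin{equation}\label{ghost}
\delta\f=p^{-N}d\Big(\sum_{i=0}^Np^if_i^{\,p^{N-i}}\Big),
\end{equation}
and the expression in brackets is the last ghost component. Hence $\delta$ is additive over every ring. Clearly $\delta(V\f)=\delta\f$. Since $[c]\f=(c^{p^i}f_i)_i$, in characteristic $p$ we also have
\begin{equation}\label{scale}
\delta([c]\f)=c^{p^N}\delta\f+c^{p^N-1}f_0^{\,p^N}dc.
\end{equation}

\begin{lemma}\label{trace}
To a square matrix $v$ over a commutative ring $B$ one can attach, functorially in $B$, a vector $\tau_s(v)\in W_{s+1}(B)$ such that:
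\begin{itemize}
\item[(i)] $\tau_s(v)$ depends only on $\det(1-Tv)$;
\item[(ii)] $\tau_s(v\oplus v')=\tau_s(v)+\tau_s(v')$;
\item[(iii)] $\delta\tau_s(v)=\tr(v^{p^s-1}dv)$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard $\det(1-Tv)^{-1}\in1+TB[[T]]$ as a big Witt vector, and let $\tau_s(v)$ be its image in $W_{s+1}(B)$. The addition of big Witt vectors is the multiplication of series, which gives (i) and (ii). The $m$-th ghost component of $\det(1-Tv)^{-1}$ is $\tr(v^m)$. For the generic matrix over $\mathbb Z$, formula (\ref{ghost}) therefore gives $\delta\tau_s(v)=p^{-s}d\tr(v^{p^s})=\tr(v^{p^s-1}dv)$. The general case follows by specialization.
\end{proof}

\subsection{The nearby cycles functor}\label{ncf}
For a scheme $X$ of finite type over $R$, the functor $R\psi$ takes constructible complexes on $X_K$ to constructible complexes on $X_{\bar k}$ with a compatible action of $G_K$. It commutes with smooth pullback and proper direct image. It preserves perversity, and by a theorem of Gabber it commutes with external tensor products \cite[\S4]{Il1}.

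\begin{theorem}[Richarz \cite{Ri}, Thm. 3.3]\label{rich}
Let $\mathbb G_m$ act linearly on an affine space $X$ over $R$, with fixed locus $X^0$ and attractor $X^+$. Let $i:X^+\to X$ be the inclusion and $\pi:X^+\to X^0$ the projection. For a $\mathbb G_m$-equivariant constructible sheaf $\mathcal F$ on $X_K$, there is a $G_K$-equivariant isomorphism $R\pi_!i^*R\psi\mathcal F\cong R\psi(R\pi_!i^*\mathcal F)$.
\end{theorem}

We also need nearby cycles over a base of higher dimension. Let $h:X\to S$ be a morphism of finite type of Noetherian schemes, $x$ a geometric point of $X$ with image $s$, and $u$ a geometric point of the strict localization $S_{(s)}$. For a constructible sheaf $\mathcal F$ on $X$, put
$$\Psi_{x,u}:=R\Gamma(X_{(x)}\times_{S_{(s)}}S_{(u)},\mathcal F),\qquad \Phi_{x,u}:=\text{Cone}(\mathcal F_x\to\Psi_{x,u}).$$

\begin{theorem}[Orgogozo \cite{Or}, Prop. 6.1; Saito \cite{Sa2}, Prop. 2.8]\label{orgo}
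Assume that $h$ is universally locally acyclic relative to $\mathcal F$ outside a closed subscheme $Z$ which is quasi-finite over $S$. Then the $\Psi_{x,u}$ are the stalks of a constructible complex whose formation commutes with base change on $S$. For specializations $u\to\xi\to s$ there is a distinguished triangle
$$\Psi_{x,\xi}\to\Psi_{x,u}\to\bigoplus_{z\in Z_{(x)}\times_{S_{(s)}}\xi}\Phi_{z,u}\to.$$
\end{theorem}

\subsection{Non-degenerate ramification}
The next statement is the rank one case of Saito's description of the singular support for non-degenerate ramification (\cite[\S3]{Sa1}, \cite[Prop. 4.13, Thm. 7.14]{Sa2}). It uses the identification of the characteristic form of $\mathcal L(\mathbf a)$ with $\delta\mathbf a$ up to sign, for which see \cite{Ma, AS, Ya}.

\begin{theorem}[Saito]\label{saito}
Let $X$ be smooth over a perfect field of characteristic $p$, let $D=\{t=0\}$ be a smooth divisor, and let $j:X\setminus D\to X$ be the inclusion. Let $m>2$ be divisible by $p^{N+1}$, and let $\mathbf a\in W_{N+1}(\mathcal O(X\setminus D))$ satisfy $p^{N-i}\operatorname{ord}_D(a_i)\geq-m$ for all $i$. Assume that the regular form $t^m\delta\mathbf a$ defines a nowhere vanishing section of $\Omega^1_X|_D$. Then the singular support of $j_!\mathcal L(\mathbf a)$ is the union of the zero section and the line bundle over $D$ spanned by this section.

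Consequently, let $h:X\to S$ be a smooth morphism to a smooth scheme, and assume that this section lies in $h^*\Omega^1_S$ at no point of $D$. Then $h$ is universally locally acyclic relative to $j_!\mathcal L(\mathbf a)$.
\end{theorem}

The conditions on $m$ place $\mathbf a$ in the $m$-th step of Matsuda's filtration and exclude the exceptional case $(p,m)=(2,2)$.

\section{The Witt vector $\f$ and its vanishing cycles}\label{sec3}
In this section we prove Theorem \ref{witt}.

\subsection{Setting the data}
Let $U$ be smooth over $k$ and $\f\in W_{N+1}(\mathcal O(U))$. On the $R$-scheme $U_R$ we form
$$\Psi_\f:=R\psi\,\mathcal L([t^{-1}]\f).$$
The same definition applies over $\bar k$, and it commutes with smooth pullback on $U$. The substitution $t\mapsto t^p$ is a universal homeomorphism, so $t^{-1}$ may be replaced by any $t^{-p^e}$ without changing $\Psi_\f$.

The perversity of $\Psi_\f[n]$ follows from Subsection \ref{ncf}. So does Theorem \ref{witt} (ii), because the sheaf attached to $[t^{-1}](\f\boxplus\f')$ is the external product over $K$ of those attached to $[t^{-1}]\f$ and $[t^{-1}]\f'$.

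\subsection{The support}
We work in families, since this will be needed for the Milnor formula.

\begin{proposition}\label{ula}
Let $U$ and $T$ be smooth over $k$ or $\bar k$, and let $\f\in W_{N+1}(\mathcal O(U\times T))$. Let $Z\subset U\times T$ be the zero scheme of the image of $\delta\f$ in $\Omega^1_{U\times T/T}$. Let $\mathcal F$ be the extension by zero of $\mathcal L([t^{-p^2}]\f)$ to $U\times T\times\A^1$. Then the projection to $T\times\A^1$ is universally locally acyclic relative to $\mathcal F$ outside $Z\times\{0\}$.
\end{proposition}

\begin{proof}
Over $t\ne0$ the sheaf is lisse and the projection is smooth, so there is nothing to prove. Put $\mathbf a=[t^{-p^2}]\f$ and $m=p^{N+2}$. Then $a_i=t^{-p^{i+2}}f_i$, so that $p^{N-i}\operatorname{ord}_t(a_i)\geq-m$. As $d(t^{-p^2})=0$, formula (\ref{scale}) gives
$$t^m\delta\mathbf a=\delta\f.$$
Outside $Z$ this form has non-zero image in $\Omega^1_{U\times T/T}$. At each such point it is therefore non-zero and does not come from $T\times\A^1$. Now apply Theorem \ref{saito} on $((U\times T)\setminus Z)\times\A^1$.
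\end{proof}

Take $T$ to be a point. At a point $x$ where $\delta\f$ does not vanish, local acyclicity identifies $(\Psi_\f)_x$ with $\mathcal F_{(x,0)}=0$. This completes the proof of Theorem \ref{witt} (i).

\subsection{The Milnor formula}
We prove Theorem \ref{witt} (iii), working over $\bar k$. By (i), near $x$ the perverse sheaf $\Psi_\f[n]$ is supported at $x$. The stalk is thus concentrated in degree $n$, and it remains to show that its Euler characteristic is $(-1)^n\mu$. We show that the ratio of the Euler characteristic to $\mu$ is the same for all $\f$, and then compute one example.

Fix $D\geq3$ bounding the degrees of the $f_i$. Let $T$ be the affine space of all Witt vectors of length $N+1$ whose components are polynomials of degree at most $D$ in $x_1,\dots,x_n$. Apply Proposition \ref{ula} to the universal vector on $\A^n\times T$.

Let $c_j$ be the coefficient of $x_j$ in the last component. The $j$-th equation of $Z$ is $c_j$ plus terms involving none of $c_1,\dots,c_n$. Hence $Z$ is an affine space of dimension $\dim T$. Let $Z^\circ$ be the open subset on which $Z\to T$ is quasi-finite. It contains the given pair $(x,\f)$, so it is irreducible, with generic point $\zeta$ say. Since $Z^\circ$ and $T$ are smooth of the same dimension, $Z^\circ\to T$ is flat. After removing $(Z\setminus Z^\circ)\times\A^1$ from the total space, we may apply Theorem \ref{orgo} over $S=T\times\A^1$ with the closed subscheme $Z^\circ\times\{0\}$.

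Let $z$ be a geometric point of $Z^\circ\times\{0\}$ with image $s$. The scheme $S_{(s)}$ is irreducible. Choose a geometric generic point $u$ of it, and let $\rho(z)$ be the Euler characteristic of $\Psi_{z,u}$. Let $\mu(z)$ be the length at $z$ of the geometric fiber of $Z^\circ\to T$. Both numbers depend only on the underlying point of $z$. Note that $\Phi_{z,u}=\Psi_{z,u}$, because $\mathcal F_z=0$.

Now let $z=(x,\tau,0)$ be a closed point, and let $\f_\tau$ be the Witt vector corresponding to $\tau$. We use the triangle of Theorem \ref{orgo} twice.

First let $\xi$ lie over the generic point of $\{\tau\}\times\A^1$. The direct sum is then empty, and by base change $\Psi_{z,\xi}=(\Psi_{\f_\tau})_x$. Thus $\rho(z)$ is the Euler characteristic of $(\Psi_{\f_\tau})_x$.

Next let $\xi$ lie over the generic point of $T\times\{0\}$. By base change $\Psi_{z,\xi}=0$, since $\mathcal F$ vanishes over $t=0$. All points indexing the direct sum lie over $\zeta$. If $r$ is their number, we get $\rho(z)=r\rho(\zeta)$. On the other hand, $Z^\circ_{(z)}$ is finite and flat over $T_{(\tau)}$, so $\mu(z)=r\mu(\zeta)$. It follows that $r\geq1$ and that $\rho(z)/\mu(z)$ does not depend on the closed point $z$.

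Finally, choose $e\in\{2,3\}$ prime to $p$, and consider the vector $(0,\dots,0,x_1^e+\dots+x_n^e)$ at the origin. Here $\mu=(e-1)^n$, and the sheaf is an ordinary Artin-Schreier sheaf. By Theorem \ref{witt} (ii), it is enough to show that for $n=1$ the stalk has dimension $e-1$.

Take the direct image under the finite map $x\mapsto y=x^e$. The direct image of the constant sheaf is the sum of the constant sheaf and of $e-1$ non-trivial Kummer sheaves extended by zero. The constant summand contributes nothing, by (i) applied to the function $y$. Each Kummer summand contributes its local Fourier transform $\mathcal F^{(0,\infty')}$, which has rank one \cite[Thm. 2.4.3]{La}. Hence the ratio is $(-1)^n$, as required. \qed

\subsection{The integral identity}
We prove Theorem \ref{witt} (iv). The attractor is $\A^{d_1}\times\{0\}\times\A^{d_3}$ and the fixed locus is $\A^{d_3}$. An invariant monomial that involves no variable of negative weight involves no variable of positive weight either. So $i^*\f=\pi^*\mathbf g$, and the projection formula gives
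$$R\pi_!i^*\mathcal L([t^{-1}]\f)\cong\mathcal L([t^{-1}]\mathbf g)(-d_1)[-2d_1].$$
The sheaf $\mathcal L([t^{-1}]\f)$ is $\mathbb G_m$-equivariant, because $\f$ is invariant. Theorem \ref{rich} now yields $R\pi_!i^*\Psi_\f\cong\Psi_{\mathbf g}(-d_1)[-2d_1]$. Taking stalks at $z$ proves the assertion. \qed

\section{Proof of Theorem \ref{main}}\label{sec4}
We assume that $\Phi$ is finite until Subsection \ref{final}. Paths are composed like maps. For a dimension vector $\gamma$, let $X_\gamma$ be the affine space of representations of $Q$, with the action of $G_\gamma=\prod_i\text{GL}_{\gamma_i}$. Put
$$\theta_\gamma:=\sum_a\tr(r_a\,da).$$
The trace pairing is perfect, so the zero scheme $Z_\gamma$ of $\theta_\gamma$ is the representation scheme defined by the relations $r_a=0$.

\subsection{Using characteristic polynomials}

\begin{proposition}\label{lift}
There are an integer $N\geq0$, independent of $\gamma$, and $G_\gamma$-invariant vectors $\f_\gamma\in W_{N+1}(\mathcal O(X_\gamma))$ such that $\delta\f_\gamma=\theta_\gamma$ and such that the restriction of $\f_{\gamma+\gamma'}$ to $X_\gamma\times X_{\gamma'}$ is $\f_\gamma\boxplus\f_{\gamma'}$.
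\end{proposition}

\begin{proof}
For a closed path $c$, let $O(c)$ be the sum of its \emph{distinct} rotations. Since $\Phi$ is invariant under rotation, we can write $\Phi=\sum_jb_jO(u_j^{e_j})$, where $b_j\in k$ and $u_j$ is a closed path which is not a proper power.

The distinct rotations of $u^e$ are indexed by the positions in $u$. By the Leibniz rule and the cyclicity of the trace, the contribution of $O(u^e)$ to $\theta_\gamma$ is therefore $\tr(u^{e-1}du)$.

Write $e_j=p^{s_j}e_j'$ with $e_j'$ prime to $p$. As $k$ is perfect, there is $\beta_j\in k$ with $\beta_j^{p^{s_j}}=b_j/e'_j$. Put $v_j=\beta_ju_j^{e_j'}$, viewed as a square matrix of functions on $X_\gamma$. Then
$$\tr\big(v_j^{p^{s_j}-1}dv_j\big)=b_j\tr\big(u_j^{e_j-1}du_j\big).$$
Take $N\geq s_j$ for all $j$, and set
$$\f_\gamma:=\sum_jV^{N-s_j}\tau_{s_j}(v_j).$$
By Lemma \ref{trace} (iii), the additivity of $\delta$ and the relation $\delta V=\delta$, we have $\delta\f_\gamma=\theta_\gamma$. Invariance follows from Lemma \ref{trace} (i). Compatibility with direct sums follows from Lemma \ref{trace} (ii) and the additivity of $V$.
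\end{proof}

For \emph{any} representation $M$ of $Q$ over $k$, given by a point $x\in X_\gamma(k)$, define
$$w(M):=\Tr\big(\sigma,(\Psi_{\f_\gamma})_x\big),$$
the alternating sum of the traces on cohomology. Since $\f_\gamma$ is invariant, this depends only on the isomorphism class of $M$. Clearly $w(0)=1$. By Theorem \ref{witt} (i), $w(M)=0$ unless $M$ belongs to $\mathcal A$.

\subsection{Using the integral identity}
Let $E$ and $F$ be objects of $\mathcal A$ of dimensions $\gamma$ and $\gamma'$. Let $\mathbb G_m\subset G_{\gamma+\gamma'}$ act by scalars on the first summand and trivially on the second. Its weight decomposition is
$$X_{\gamma+\gamma'}=X_+\times X_-\times(X_\gamma\times X_{\gamma'}),\qquad X_+=\bigoplus_{a:i\to j}\Hom(F_i,E_j),$$
with weights $1$, $-1$ and $0$. A point $x\in X_+(k)$ defines an extension $M_x$ of $F$ by $E$, corresponding to the point $(x,0,(E,F))$.

The element $\sigma$ makes $\Psi_{\f_{\gamma+\gamma'}}$ a complex of Weil sheaves. The Grothendieck trace formula, Theorem \ref{witt} (iv) and (ii), and Proposition \ref{lift} then give
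$$\sum_{x\in X_+(k)}w(M_x)=|X_+(k)|\,w(E)w(F).$$
The map $X_+(k)\to\Ext^1_Q(F,E)$ is linear and surjective. The subset $\Ext^1_{\mathcal A}(F,E)$ consists of the classes whose middle term lies in $\mathcal A$, and $w$ vanishes on all other middle terms. Hence
\begin{equation}\label{key}
\sum_{\alpha\in\Ext^1_{\mathcal A}(F,E)}w(M_\alpha)=|\Ext^1_Q(F,E)|\,w(E)w(F).
\end{equation}

Riedtmann's formula reads
$$[E]\cdot[F]=\sum_{\alpha\in\Ext^1_{\mathcal A}(F,E)}\frac{|\Aut M_\alpha|}{|\Aut E|\,|\Aut F|\,|\Hom(F,E)|}\,[M_\alpha].$$
Moreover $|\Ext^1_Q(F,E)|/|\Hom(F,E)|=q^{-\chi(\gamma',\gamma)}$. Combining these with (\ref{key}), we obtain
$$I([E]\cdot[F])=q^{\frac12\chi(\gamma+\gamma',\gamma+\gamma')-\chi(\gamma',\gamma)}\,\frac{w(E)w(F)}{|\Aut E|\,|\Aut F|}\,\hat e_{\gamma+\gamma'}.$$
The exponent equals $\frac12\big(\chi(\gamma,\gamma)+\chi(\gamma',\gamma')+\langle\gamma,\gamma'\rangle\big)$. The right hand side is thus $I([E])I([F])$, which proves Theorem \ref{main} (i).

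\subsection{Using the Milnor formula}
Let $M\in\mathcal A$ correspond to $x\in X_\gamma(k)$. Choose an affine subspace $Y\subset X_\gamma$ through $x$ whose direction is complementary to the image of $\text{Lie}\,G_\gamma$ in $T_xX_\gamma$. The action map $m:G_\gamma\times Y\to X_\gamma$ is smooth at $(1,x)$, and $m^*\f_\gamma$ is the pullback of $\f_\gamma|_Y$. By smooth base change,
$$(\Psi_{\f_\gamma})_x\cong(\Psi_{\f_\gamma|_Y})_x.$$

The formation of the zero scheme of a $1$-form also commutes with smooth pullback. So the zero scheme of $\delta(\f_\gamma|_Y)$ is $Z_\gamma\cap Y$ near $x$. The morphism $Z_\gamma\cap Y\to[Z_\gamma/G_\gamma]$ is smooth at $x$, and it identifies the tangent space at $x$ with $\Ext^1_{\mathcal A}(M,M)$. The completed local ring of $Z_\gamma\cap Y$ at $x$ is therefore the miniversal deformation ring of $M$.

Theorem \ref{main} (iii) now follows from Theorem \ref{witt} (i) and (iii). If $\Ext^1_{\mathcal A}(M,M)=0$, the length is one. Then $w(M)$ is, up to sign, the eigenvalue of $\sigma$ on a line, so it is not zero. This proves (ii).

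\subsection{The final step of the proof}\label{final}
Let $\Phi$ be infinite. Let $\Phi_D$ be the sum of its terms of length at most $D$, and let $\mathcal A_D$ and $w_D$ be the category and the function attached to $\Phi_D$.

Paths of length at least $D$ act as zero on a nilpotent representation of total dimension at most $D$. Such a representation thus lies in $\mathcal A$ if and only if it lies in $\mathcal A_D$. Extensions of nilpotent representations are nilpotent. So for fixed $E,F\in\mathcal A$ and all large $D$, both objects lie in $\mathcal A_D$ and $\Ext^1_{\mathcal A}(F,E)=\Ext^1_{\mathcal A_D}(F,E)$.

Choose a non-principal ultrafilter on the positive integers. Let $w(M)$ be the class of the sequence $(w_D(M))_D$ in the corresponding ultrapower of $\Ql$. This ultrapower is an algebraically closed field of characteristic zero with the cardinality of the continuum, so we may identify it with $\Ql$.

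Each instance of (\ref{key}) is a polynomial equation with integer coefficients in finitely many values of $w$. It holds for $w_D$ when $D$ is large, so it holds for $w$. As above, this gives (i). If $\Ext^1_{\mathcal A}(M,M)=0$, then $w_D(M)\neq0$ for all large $D$, so $w(M)\neq0$. The proof of Theorem \ref{main} is complete. \qed

\begin{example}\label{heil}
Take one loop $x$ and $\Phi=x^p$. Then $Z_1=\Spec k[x]/(x^{p-1})$. For $p$ odd, this is not the critical scheme of any function on a smooth scheme. Indeed, the splitting lemma would reduce such a function to a series in one variable whose derivative has order $p-1$. But the coefficient of $x^{p-1}$ in a derivative is zero.

Our construction gives $\f_1=[x]\in W_2(k[x])$. The sheaf $\mathcal L([y])$ has Swan conductor $p$ at infinity, so $H^1_c(\A^1_{\bar k},\mathcal L([y]))$ has dimension $p-1$. Extend $\mathcal L([x/t])$ by zero to $\mathbb P^1_K$. Its nearby cycles are supported at $0$ and $\infty$, hence are concentrated in degree one. By proper base change their total dimension is $p-1$. By the Milnor formula, the point $0$ already accounts for all of it.

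The substitution $y=x/t$ therefore identifies $(\Psi_{\f_1})_0$ with $R\Gamma_c(\A^1_{\bar k},\mathcal L([y]))$. For $q=p$, the weight of the simple module is thus
$$\sum_{a=0}^{p-1}\psi(a^p),\qquad\psi:\mathbb Z/p^2\to\Ql^\times,$$
which is Heilbronn's exponential sum.
\end{example}

\begin{remark}\label{limit}
The complex $\Psi_\f$ is not determined by $\delta\f$. Already for $N=0$, the functions $0$ and $x^p$ on $\A^1$ have the same differential. The first gives the constant sheaf. The second gives zero, since $\mathcal L(x^p/t^p)\cong\mathcal L(x/t)$. Proposition \ref{lift} makes a coherent choice for all dimension vectors by using the basis of paths. For a compact Calabi-Yau threefold one would need such a choice compatibly across all local charts, and we do not know whether it exists.
\end{remark}

\end{document}
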